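# Box crossings and continuity of the phase transition for non-planar two-dimensional Ising models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider ferromagnetic Ising models on slabs $\mathbb Z^2\times S$ with arbitrary finite-range couplings that have the symmetries of the square lattice. We prove that the critical FK representation satisfies Russo–Seymour–Welsh bounds at all large scales, uniformly in the boundary conditions. Consequently the magnetization vanishes at the critical point, the critical Gibbs state is unique, and critical correlations decay at least polynomially. The proof uses no duality, integrability, reflection positivity or smallness assumption.

## 1. Introduction

### 1.1 Results

Let $S$ be a finite set and $\mathbb V=\mathbb Z^2\times S$. Write $\bar x\in\mathbb Z^2$ for the projection of $x\in\mathbb V$. Let $|\cdot|$ be the Euclidean norm and $\|\cdot\|$ the sup norm. Fix couplings $J_{xy}=J_{yx}\ge0$ such that:

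* for some $R\ge1$, $J_{xy}=0$ whenever $|\bar x-\bar y|>R$;
* the graph $\mathbb G$ on $\mathbb V$ with edges $\{xy:J_{xy}>0\}$ is connected;
* $J$ is invariant under $(z,s)\mapsto(gz,s)$ for every translation, rotation and reflection $g$ of $\mathbb Z^2$.

This class contains the nearest-neighbour models on all slabs $\mathbb Z^2\times\{0,\dots,k\}^{d-2}$ and all the finite-range models on $\mathbb Z^2$ considered in [ADTW].

The Ising weight is $\exp(\beta\sum J_{xy}\sigma_x\sigma_y+h\sum\sigma_x)$, with $h=0$ unless stated otherwise. Put $m(\beta,h)=\max_x\langle\sigma_x\rangle^+_{\beta,h}$ and $\beta_c=\inf\{\beta:m(\beta,0)>0\}\in(0,\infty)$.

For a finite subgraph $G$, let $\phi^\xi_G$ be the random-cluster (FK) measure with cluster weight $2$, edge parameters $1-e^{-2\beta J_e}$ and boundary condition $\xi$. The free and wired conditions are written $0$ and $1$.

Vertex sets are identified with the subgraphs they induce. Put
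$$\Lambda_n(z)=\{x:\|\bar x-z\|\le n\},\qquad \Lambda_n=\Lambda_n(0),\qquad A(a,b)=\Lambda_b\setminus\Lambda_a,$$
and $[\Omega]=\{x:\bar x\in\Omega\}$ for $\Omega\subset\mathbb R^2$. Walks project to polygonal curves. A *circuit* in $A(a,b)$ is a cycle in $A(a,b)$ whose projection has odd winding number around the origin.

**Theorem 1.** Let $\beta=\beta_c$, $0<a<b$ and $\kappa,\varepsilon>0$. There is $c>0$ such that the following hold for all large $n$ and all boundary conditions $\xi$.

1. $\phi^\xi_{A(an,bn)}(\text{there is an open circuit})\ge c$.
2. $\phi^\xi_{A(an,bn)}(\Lambda_{an+R}\not\leftrightarrow\Lambda_{bn-R}^c)\ge c$.
3. Let $G=[(-\varepsilon n,\kappa n+\varepsilon n)\times(-\varepsilon n,n+\varepsilon n)]$. Let $\mathcal C$ be the event that an open path in $\{0\le\bar x_2\le n\}$ joins $\{\bar x_1\le0\}$ to $\{\bar x_1\ge\kappa n\}$. Then $c\le\phi_G^\xi(\mathcal C)\le1-c$.

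**Corollary 2.** The phase transition is continuous: $m(\beta_c,0)=0$, and the Gibbs state at $\beta_c$ is unique. Moreover, there are $\alpha,C>0$ such that, for $\bar x=0$, $\bar y\ne0$, $n\ge1$, $\beta\ge\beta_c$ and $h\ge0$,
$$\langle\sigma_x\rangle^+_{\Lambda_n,\beta_c}\le Cn^{-\alpha},\qquad \langle\sigma_x\sigma_y\rangle_{\beta_c}\le C|\bar y|^{-2\alpha},\qquad m(\beta,h)\le C(\beta-\beta_c+h)^{\frac{\alpha}{\alpha+2}}.$$

We do not identify the exponent $\alpha$.

### 1.2 Previous results

**Planar models.** For the nearest-neighbour model on $\mathbb Z^2$, continuity goes back to Onsager and Yang, and the crossing bounds are due to Duminil-Copin, Hongler and Nolin [DHN]. The general crossing theories of Duminil-Copin and Tassion [DT] and of Köhler-Schindler and Tassion [KT] are planar. So is Baldasso's recent continuity criterion [Ba], which also assumes decoupling.

**Independent percolation.** On slabs, continuity was proved by Duminil-Copin, Sidoravicius and Tassion [DST], and crossing bounds by Newman, Tassion and Wu [NTW] and by Basu and Sapozhnikov [BS]. In 2026, continuity on $\mathbb Z^d$ was obtained through the Kozma–Nitzan inequality. Jiang, Lang and Sun [JLS] extended that inequality to FK measures, leaving its use at criticality open.

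**Ising models in higher dimensions.** Aizenman, Duminil-Copin and Sidoravicius [ADS] proved continuity on $\mathbb Z^3$, and [P] gives a polynomial one-arm bound there. The criterion of [ADS] is verified through the infrared bound, which gives no decay for finite-range models in two dimensions.

**Non-planar two-dimensional Ising models.** The transition is known to be sharp [ABF, MR]. Aizenman, Duminil-Copin, Tassion and Warzel [ADTW] proved that critical boundary correlations are asymptotically Pfaffian. They also showed that the critical infinite-volume current contains infinitely many circuits around the origin. For weak perturbations of the planar model, renormalization gives the scaling limits of energy and boundary spin correlations [GGM, CGG].

To my knowledge, both Theorem 1 and the equality $m(\beta_c,0)=0$ were open for the present class, including nearest-neighbour slabs.

### 1.3 Method and credits

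We build on the gluing lemma of Manolescu and Raoufi [MR], which develops an idea of [DST]. If the projections of two open paths cross, the paths can be joined by a local surgery along a canonically chosen path. The location of the surgery can be recovered afterwards, so only finite energy is needed. Like [MR], we use a constant-cost version (Lemma 9) and a high-probability version (Lemma 11), here adapted to circuits.

The argument of [MR] increases the parameter and works in infinite volume. To work at $\beta_c$ and control boundary conditions, we add two arguments.

* Section 3 obtains crossings under free boundary conditions by counting the translations that make two Ising backbones cross.
* Section 6 transfers disconnection bounds from free to wired boundary conditions by a rank bound over $\mathbb F_2$.

Backbones, switching and the use of their crossings in two dimensions go back to Aizenman [A]. A second-moment method for FK-Ising crossings appears in [DHN]. The outline of Section 5 follows [DST]. Deriving mixing from switching is an idea used in [AD, GPPS].

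## 2. Preliminaries

### 2.1 Standard facts

We use the following properties of FK measures [G]: the FKG inequality, finite energy, monotonicity in $\beta$ and in $\xi$, the domain Markov property, and the Edwards–Sokal coupling. In particular, conditionally on the edges outside a subgraph $H$, the law on $H$ lies stochastically between $\phi_H^0$ and $\phi^1_H$.

Write $\langle xy\rangle_G=\langle\sigma_x\sigma_y\rangle_G=\phi^0_G(x\leftrightarrow y)$, and let $\langle xy\rangle$ be its increasing infinite-volume limit. We use Griffiths' inequalities and Lebowitz' inequality [Le]:
$$\langle\sigma_x\sigma_y\sigma_u\sigma_v\rangle_G\le\langle xy\rangle_G\langle uv\rangle_G+\langle xu\rangle_G\langle yv\rangle_G+\langle xv\rangle_G\langle yu\rangle_G .$$

Put $t_e=\tanh(\beta J_e)$ and
$$\chi=\chi(\beta)=\sum_{x:\,\bar x=0}\ \sum_{y\in\mathbb V}\langle xy\rangle.$$
If $\chi<\infty$, there is $n$ such that $\sum_{u\in\Lambda_n,\,v\notin\Lambda_n}\langle xu\rangle_{\Lambda_n}t_{uv}<1$ whenever $\bar x=0$. This condition is open in $\beta$. By the Simon–Lieb inequality [Si, Li], it implies exponential decay of correlations and zero magnetization. Hence $\{\beta:\chi<\infty\}=[0,\beta_0)$ with $0<\beta_0\le\beta_c$. Since $\chi$ is a supremum of continuous functions, $\chi\to\infty$ as $\beta\uparrow\beta_0$.

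Constants $c,C$ are positive and may change from line to line. They depend on $J$ and on fixed geometric parameters, but not on $n$ or on $\beta\in[\beta_0/2,\beta_c]$.

Fix an integer $r$ such that vertices with $|\bar x-\bar y|\le R+1$ are at graph distance at most $r$. Two sets are *near* if their graph distance is at most $r$. Let $N(H)$ be the set of vertices near $H$. Our substitute for planarity is the following fact:

> Two walks whose projections come within distance $1$ of each other are near.

We also use a *covering argument*. Suppose that a crossing event forces $\Lambda_m(z)\leftrightarrow\Lambda_{2m}(z)^c$ for at least one $z$ in a finite set $Z$. By FKG, the probability of no crossing is at least the product, over $z\in Z$, of the probabilities of $\Lambda_m(z)\not\leftrightarrow\Lambda_{2m}(z)^c$.

### 2.2 Even subgraphs

For an edge set $\eta$, let $\partial\eta$ be its set of odd-degree vertices, and put $t^\eta=\prod_{e\in\eta}t_e$. Call $\eta$ an *even subgraph* if $\partial\eta=\emptyset$. On a finite multigraph $G$, let $Z_G(U)=\sum_{\partial\eta=U}t^\eta$, and let $\mathbf P_G^U$ be the corresponding probability measure. The high-temperature expansion reads
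$$\langle xy\rangle_G=Z_G(\{x\}\triangle\{y\})/Z_G(\emptyset).$$

The following are the coupling of [GJ] and a form of the switching lemma.

**Lemma 3.**

(a) Let $\eta\sim\mathbf P^\emptyset_G$, and let $\mathbf b$ be an independent Bernoulli percolation with parameters $t_e$. Then $\omega=\eta\cup\mathbf b$ has law $\phi_G^0$. Given $\omega$, the set $\eta$ is a uniform even subgraph of $\omega$.

(b) Let $G\subset G'$. Give weight $t^{\eta_1}t^{\eta_2}$ to each pair $\eta_1\subset G'$, $\eta_2\subset G$. Let $\zeta$ be an independent Bernoulli percolation on $G$ with parameters $t_e^2$. Set
$$\tau=\eta_1\triangle\eta_2,\qquad\mathbf m=(\eta_1\cup\eta_2\cup\zeta)\cap G.$$
The weight of $(\eta_1,\eta_2,\mathbf m)$ depends only on $(\tau,\mathbf m)$. In particular, it is unchanged when $(\eta_1,\eta_2)$ is replaced by $(\eta_1\triangle F,\eta_2\triangle F)$ with $F\subset\mathbf m$.

*Proof.* In (a), the joint weight is $t^\omega\prod_{e\notin\omega}(1-t_e)$. If $\omega$ has $k(\omega)$ clusters, it has $2^{|\omega|-|V(G)|+k(\omega)}$ even subgraphs. Since $2t_e/(1-t_e)=e^{2\beta J_e}-1$, summing over them gives the FK weight.

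In (b), the weight is $t^\tau\prod_{e\in\mathbf m\setminus\tau}t_e^2\prod_{e\in G\setminus\mathbf m}(1-t_e^2)$. ∎

### 2.3 Backbones

Order the edges at each vertex of $\mathbb G$ in a translation-invariant way. Given $\eta$ with $\partial\eta=\{x\}\triangle\{y\}$, start at $x$. At the current vertex, examine in order the edges not yet examined, and traverse the first one that belongs to $\eta$. Stop on first reaching $y$. By parity, the procedure cannot get stuck earlier.

The resulting walk $\gamma$ is the *backbone* of $\eta$. It is trivial if $x=y$. The set $F(\gamma)$ of examined edges is determined by $\gamma$.

Define $\rho_G(\gamma)=\langle xy\rangle_G\,\mathbf P_G^{\{x\}\triangle\{y\}}(\text{the backbone is }\gamma)$. For a possible backbone $\gamma$ in $G$,
$$\rho_G(\gamma)=t^\gamma\,\frac{Z_{G\setminus F(\gamma)}(\emptyset)}{Z_G(\emptyset)}=t^\gamma\,\Big\langle\prod_{uv\in F(\gamma)\cap G}(1+t_{uv}\sigma_u\sigma_v)\Big\rangle_{G\setminus F(\gamma)}^{-1}.\tag{1}$$
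By Griffiths' inequalities, this decreases as $G$ grows. Its infinite-volume limit $\rho(\gamma)$ therefore satisfies
$$\rho_G(\gamma)\ge\rho(\gamma)\qquad\text{for }\gamma\subset G.\tag{2}$$

Split $\gamma$ into $\gamma_1$ and $\gamma_2$ at its first vertex outside $\Lambda_k(\bar x)$. By (1), $\rho_G(\gamma)=\rho_G(\gamma_1)\rho_{G\setminus F(\gamma_1)}(\gamma_2)$. Summing gives
$$\sum_{\gamma\text{ from }x,\ \gamma\not\subset\Lambda_k(\bar x)}\rho_G(\gamma)\le\chi\sum_{z\notin\Lambda_k(\bar x)}\langle xz\rangle.\tag{3}$$
For $\beta<\beta_0$, the right side decays exponentially in $k$, locally uniformly in $\beta$. So no mass is lost in the limit, and $\sum_{\gamma:x\to y}\rho(\gamma)=\langle xy\rangle$.

Let $D_4$ be the symmetry group of the square. From now on, choose the ordering uniformly among its eight images under $D_4$, and average $\rho_G$ and $\rho$ accordingly. Then (2) and (3) still hold, and $\rho$ has all the symmetries of $\mathbb Z^2$.

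**Lemma 4.** For a finite subgraph $G$ with graph distance $d_G$, and vertices $x,y,u,v$ of $G$,
$$\sum_{\gamma:x\to y}\ \sum_{\gamma':u\to v}\rho_G(\gamma)\rho_G(\gamma')\,\mathbf 1[d_G(\gamma,\gamma')\le r]\le C\langle xv\rangle_G\langle uy\rangle_G.$$

*Proof.* Use Lemma 3(b) with $G'=G$, $\partial\eta_1=\{x\}\triangle\{y\}$ and $\partial\eta_2=\{u\}\triangle\{v\}$. If the backbones are within distance $r$, then $\zeta$ joins them with probability at least $(\min_e t_e)^{2r}$. In that case $\mathbf m$ contains a path from $y$ to $v$.

Choose such a path as a function of $\mathbf m$, and take its symmetric difference with both $\eta_1$ and $\eta_2$. This map is injective and preserves weights. The new source sets are $\{x\}\triangle\{v\}$ and $\{u\}\triangle\{y\}$. ∎

## 3. Crossings with free boundary conditions

Throughout this section, $\beta_0/2\le\beta<\beta_0$.

### 3.1 A typical backbone has a single length scale

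Let $\mathbb P(\gamma)=\rho(\gamma)/\chi$. This is a $D_4$-invariant probability measure on walks starting in $\{0\}\times S$. Let $D(\gamma)$ be the Euclidean diameter of the projection of $\gamma$, and let $V(\gamma)\in\mathbb Z^2$ be its displacement from start to end. Define
$$L=L(\beta)=\mathbb E[D].$$

The function $L$ is finite and continuous. Indeed, for each ordering, the infinite-volume limit of (1) equals $t^\gamma\langle\prod_{uv\in F(\gamma)}(1+t_{uv}\sigma_u\sigma_v)^{-1}\rangle$. This is continuous in $\beta$ because the Gibbs state is unique, and (3) controls the tails.

Also, $\mathbb P(D\le k)\le|S|^2(2k+1)^2/\chi$. Therefore $L\to\infty$ as $\beta\uparrow\beta_0$, and $L$ takes every sufficiently large value.

**Lemma 5.** Suppose that $p$ is the difference of the projections of two vertices of a walk $\gamma$, and likewise $p'$ for $\gamma'$. Then $\gamma'+z$ is near $\gamma$ for at least $|\det(p,p')|$ values of $z\in\mathbb Z^2$.

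*Proof.* Assume that the determinant is nonzero. Let $K,K'$ be projected subcurves with displacements $p,p'$. For any $w\in\mathbb R^2$, the bi-infinite curves $K+\mathbb Zp$ and $w+K'+\mathbb Zp'$ follow two non-parallel lines at bounded distance, so they intersect.

Thus the translates of the compact set $K-K'$ by $\mathbb Zp+\mathbb Zp'$ cover the plane. Its area is therefore at least $|\det(p,p')|$, and it meets at least that many unit squares centred at lattice points. For each such centre $z$, the curves $K$ and $K'+z$ come within distance $1$. ∎

Call a walk *good* if $D\le L/\delta$ and $V$ is at distance at least $\delta L$ from each of the four reflection axes of $D_4$.

**Lemma 6.** There is $\delta\in(0,1)$ such that $\mathbb P(\text{good})\ge\frac12$ for all $\beta$ close enough to $\beta_0$.

*Proof.* Let $Y\subset\mathbb Z^2$ be finite and invariant under rotation by $\pi/2$. We claim that
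$$L\,\mathbb E[D\,;\,V\in Y]\le C|Y|.\tag{4}$$

Sum the infinite-volume limit of Lemma 4 over all $x,y,u,v$ with $\bar x=0$ and $\bar v-\bar u\in Y$. On the right, sum over $y$, then $u$, then $v$ and $x$. The result is at most $C\chi^2|Y|$.

On the left, apply Lemma 5 with $p,p'$ realizing the two diameters. Average $\gamma'$ with its rotation by $\pi/2$, and use
$$|\det(p,p')|+|\det(p,p'^\perp)|\ge|p||p'|.\tag{5}$$
The left side is then at least $\frac12\chi^2\,\mathbb E[D]\,\mathbb E[D;V\in Y]$. This proves (4).

Since $|V|\le D$, (4) gives $\mathbb P(k/2<D\le k)\le Ck/L$ for $k\ge1$. Summing over dyadic scales, and using Markov's inequality for the upper tail, we get
$$\mathbb P(D\le\varepsilon L)\le C\varepsilon+|S|^2/\chi,\qquad\mathbb P(D>L/\varepsilon)\le\varepsilon.$$

Now let $Y$ consist of the lattice points of norm at most $L/\varepsilon$ that lie within $\delta L$ of a reflection axis. Then $|Y|\le C(\delta L+1)L/\varepsilon$, so (4) gives
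$$\mathbb P(D>\varepsilon L,\ V\in Y)\le C(\delta+1/L)/\varepsilon^2.$$
Choose $\varepsilon$ small, then $\delta<\varepsilon$ small, then $\beta$ close to $\beta_0$. ∎

Fix this $\delta$. For each such $\beta$, choose $s\in S$ so that the good walks from $(0,s)$ have total $\rho$-weight at least $\chi/(2|S|)$.

### 3.2 Moving an endpoint

For a vertex $y$ and a unit vector $\mathbf e\in\mathbb R^2$, put
$$B(y)=\{v:|\bar v-\bar y|\le2L/\delta\},\qquad T(y,\mathbf e)=\{v\in B(y):(\bar v-\bar y)\cdot\mathbf e\ge\delta L/2\}.$$

**Lemma 7.** Let $\beta$ be close to $\beta_0$ and put $\ell=\delta L/10$. Let $G\supset B(y)$ be finite, and let $x\in G$ lie in $\mathbb Z^2\times\{s\}$. Then
$$\sum_{v\in T(y,\mathbf e)}\langle xv\rangle_G\ \ge\ \begin{cases}c\,\chi&\text{if }|\bar x-\bar y|<\ell,\\ c\,L^2\langle xy\rangle_G&\text{if }|\bar x-\bar y|\ge\ell.\end{cases}$$

*Proof.* We may assume $\ell\ge rR$. The *head* of a good walk is its initial segment, stopped when its projection is first at distance at least $\ell$ from the starting point. Consider a good walk with displacement $V$ and head displacement $p'$. We claim that for every $p$ with $|p|\ge\ell$, some $g\in D_4$ satisfies
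$$|\det(p,gp')|\ge\ell^2/2\qquad\text{and}\qquad gV\cdot\mathbf e\ge\delta L.\tag{6}$$

By (5), the first inequality holds for some pair of rotations $\pm g_1$ and some pair of reflections $\pm g_2$. The vectors $g_1V$ and $g_2V$ are mirror images in one of the four reflection axes. Use coordinates along this axis and its perpendicular, which is also a reflection axis. The four vectors $\pm g_1V,\pm g_2V$ become $(\pm w_1,\pm w_2)$ with $w_1,w_2\ge\delta L$. One of them satisfies the second inequality. This proves the claim.

By $D_4$-invariance, at least one eighth of the weight of good walks satisfies (6) with $g=\mathrm{id}$. The same holds among good walks from $(0,s)$.

Suppose that $|\bar x-\bar y|<\ell$. Good walks from $x$ with $V\cdot\mathbf e\ge\delta L$ lie in $B(y)$ and end in $T(y,\mathbf e)$. By (2), the sum is at least $\chi/(16|S|)$.

Suppose now that $|\bar x-\bar y|\ge\ell$. Fix a backbone $\gamma:x\to y$ in $G$. Take its final segment, starting from its last vertex at projected distance at least $\ell$ from $\bar y$. Let $p$ be the displacement of this segment.

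By Lemma 5, every good walk satisfying (6) with $g=\mathrm{id}$ has at least $\ell^2/2$ translates whose head is near this segment. Each such translate starts within $5\ell=\delta L/2$ of $\bar y$. It therefore lies in $B(y)$ and ends in $T(y,\mathbf e)$. The path of length at most $r$ joining its head to $\gamma$ also lies in $B(y)$.

By (2), these translates have total $\rho_G$-weight at least $\chi\ell^2/32$. Multiply by $\rho_G(\gamma)$, sum over $\gamma$, and apply Lemma 4:
$$\frac{\chi\ell^2}{32}\langle xy\rangle_G\le C\sum_{v\in T(y,\mathbf e)}\langle xv\rangle_G\sum_u\langle uy\rangle_G\le C\chi\sum_{v\in T(y,\mathbf e)}\langle xv\rangle_G.$$
Dividing by $\chi$ completes the proof. ∎

**Proposition 8.** Let $\Omega\subset\mathbb R^2$ be bounded, open and connected, and let $O_1,O_2\subset\Omega$ be open and nonempty. Let $X$ count the pairs $(x,y)\in[nO_1]\times[nO_2]$ joined by an open path in $[n\Omega]$.

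For every sufficiently small $\varepsilon>0$, there are $c,C$ with the following property. If $n$ is large, $L(\beta)=\varepsilon n$, and $G\supset[n\Omega]$ is finite, then
$$\phi^0_G[X]\ge cn^2\chi,\qquad\phi_G^0[X^2]\le C(n^2\chi)^2.\tag{7}$$
Consequently $\phi^0_{[n\Omega]}([nO_1]\leftrightarrow[nO_2])\ge c$, both at this $\beta$ and at $\beta_c$.

*Proof.* Put $d=8\varepsilon/\delta^3$. For small $\varepsilon$, there are points $w_0,\dots,w_k$ with $|w_i-w_{i+1}|\le d$ whose closed discs of radius $4d$ lie in $\Omega$. We can take the first disc inside $O_1$ and the last inside $O_2$.

Let $w=nw_i$, and suppose that $\Delta=|\bar y-w|\ge dn=8L/\delta^3$. Let $\mathbf e$ point from $\bar y$ to $w$. Every $v\in T(y,\mathbf e)$ satisfies
$$|\bar v-w|^2\le\Delta^2-\delta L\Delta+4L^2/\delta^2\le(\Delta-\delta L/4)^2.\tag{8}$$

Fix $x\in\mathbb Z^2\times\{s\}$ with $|\bar x-nw_0|\le dn$, and start from $y=x$. Repeatedly replace $y$ by a vertex $v\in T(y,\mathbf e)$ that maximizes $\langle xv\rangle_{[n\Omega]}$. Aim at $nw_1$ until $\bar y$ is within $dn$ of it, then at $nw_2$, and so on.

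By (8), a bounded number of steps brings $\bar y$ within $dn$ of $nw_k$. At all times $\bar y$ is within $2dn$ of its current target, so $B(y)\subset[n\Omega]$. Since $|T(y,\mathbf e)|\le CL^2$, Lemma 7 shows by induction that $\langle xy\rangle_{[n\Omega]}\ge c\chi/L^2$ after every step.

One more application of Lemma 7 gives $\sum_{v\in[nO_2]}\langle xv\rangle_{[n\Omega]}\ge c\chi$. There are at least $cn^2$ choices of $x$. Monotonicity in the domain now gives the first bound in (7).

By the Edwards–Sokal coupling, $\phi^0_G(x\leftrightarrow y,\ x'\leftrightarrow y')\le\langle\sigma_x\sigma_y\sigma_{x'}\sigma_{y'}\rangle_G$. Lebowitz' inequality then gives $\phi^0_G[X^2]\le3(|[n\Omega]|\,\chi)^2$. The last assertion follows from the Cauchy–Schwarz inequality and monotonicity in $\beta$. ∎

## 4. Gluing crossings into circuits

Let $\Sigma$ be the set of edges whose projection crosses the half-line $(0,\infty)\times\{1/2\}$. In this section, a walk is *odd* or *even* according to the parity of its number of steps in $\Sigma$. In an annulus of large inner radius, every odd closed walk contains a circuit.

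Let $G$ be a finite vertex set. Let $H$ be a vertex set such that $N(H)\subset G$ and no edge of $\Sigma$ has an endpoint in $N(H)$. Fix $x,y\in H$ and an order on the self-avoiding paths from $x$ to $y$ in $H$. Let $\Gamma$ be the first such path that is open, and put $N=N(\Gamma)$. Define three events, each of which requires that $\Gamma$ exists:

* $E_0$: there is an open odd walk from $N$ to $N$;
* $E_1$: there is an open odd walk from $\Gamma$ to $N$;
* $E_2$: there is an open odd walk from $\Gamma$ to $\Gamma$.

On $E_2$ there is an open odd closed walk, because $\Gamma$ contains no edge of $\Sigma$.

**Lemma 9.** $\phi_G^0(E_0)\le C\phi^0_G(E_2)$, where $C$ does not depend on $G,H,x,y$.

*Proof.* For $i=0,1$, we map each $\omega\in E_i\setminus E_{i+1}$ to some $\omega'\in E_{i+1}$ with the same $\Gamma$. There will be an edge $e\notin\Gamma$, incident to $\Gamma$, with two properties:

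* closing $e$ in $\omega'$ destroys $E_{i+1}$;
* $\omega$ and $\omega'$ differ only within graph distance $r+1$ of $e$.

This suffices. By splitting a walk at its visits to $\Gamma$, we can witness $E_{i+1}$ by a walk with no interior vertex on $\Gamma$. Such a walk uses at most two edges incident to $\Gamma$, and $e$ must be one of them. So each $\omega'$ has boundedly many preimages, and finite energy gives $\phi^0_G(E_i\setminus E_{i+1})\le C\phi^0_G(E_{i+1})$.

*The map for $i=0$.* Let $K$ be an open cluster containing an odd walk from $N$ to $N$. Every vertex of $K$ is joined by an open odd walk to one of the two ends of that walk. Since $E_1$ fails, $K\cap\Gamma=\emptyset$.

Take $u\in K$ closest to $\Gamma$, and a geodesic $\pi$ in $\mathbb G$ from $u$ to $\Gamma$. Let $e$ be its last edge. The path $\pi$ has length at most $r$, and its interior avoids $K$ and $\Gamma$. Close all edges at the interior vertices of $\pi$, then open $\pi$.

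Now $e$ is a bridge separating $K$ and the interior of $\pi$ from $\Gamma$. No self-avoiding open path from $x$ to $y$ uses a new edge, so $\Gamma$ is unchanged. The event $E_1$ holds. If $e$ is closed, the cluster of $\Gamma$ is a subgraph of its cluster in $\omega$, so $E_1$ fails.

*The map for $i=1$.* Since $E_2$ fails, all open walks from $\Gamma$ to a given vertex of its cluster have the same parity. Call that vertex odd or even accordingly.

Take an odd vertex $u$ closest to $\Gamma$, and a geodesic $\pi$ from $u$ to $\Gamma$, with last edge $e$. Its length is at most $r$, and its set $I$ of interior vertices contains no odd vertex. Obtain $\omega_0$ from $\omega$ by closing all edges incident to $I$.

Suppose first that $u\leftrightarrow\Gamma$ in $\omega_0$. Put $\omega'=\omega_0\cup\pi$. This creates an odd walk from $\Gamma$ to $\Gamma$, and closing $e$ destroys all such walks. A self-avoiding open path from $x$ to $y$ in $H$ that used an edge of $\pi$ would traverse all of $\pi$. It would then contain an $\omega_0$-open path in $H$ from $u$ to $x$ or $y$. That path is even, contradicting the choice of $u$. So $\Gamma$ is unchanged.

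Suppose instead that $u\not\leftrightarrow\Gamma$ in $\omega_0$. Follow an $\omega$-open path from $u$ to $\Gamma$ until it first enters $I$, through an edge $f$ and at a vertex $w$. The vertex $w$ is even, so the portion from $u$ to $w$ is odd. Put $\omega'=\omega_0\cup\pi\cup\{f\}$.

This portion and the part of $\pi$ between $w$ and $u$ form an odd closed walk. The set consisting of $I$ and the $\omega_0$-cluster of $u$ is attached to the rest of $\omega'$ only through the bridge $e$. So $\Gamma$ is unchanged, $E_2$ holds, and closing $e$ destroys $E_2$. ∎

**Proposition 10.** For $0<a<b$ and large $n$, at $\beta_c$,
$$\phi^0_{A(an,bn)}(\text{there is an open circuit})\ge c.$$

*Proof.* Put $G=A(an,bn)$ and $d=\min(a,b-a)/10$. Define
$$\Omega=\big(\{a+4d<\|w\|<a+5d\}\setminus\{w_1>0,\ |w_2|\le d\}\big)\ \cup\ \{a+d<w_1<a+5d,\ d<|w_2|<2d\}.$$
This is a C-shaped corridor whose two ends turn inward. Let $O_1,O_2$ be its two tips, the components of $\{a+d<w_1<a+2d,\ d<|w_2|<2d\}$.

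The rectangle $Q=(a+2d,a+3d)\times(-4d,4d)$ crosses both ends of the corridor. Let $\mathcal Q$ be the event that an open path in $[nQ]$ joins $\{\bar x_2>3dn\}$ to $\{\bar x_2<-3dn\}$.

Choose $\varepsilon$ small enough for Proposition 8 to apply to both $\Omega$ and $Q$. Work at $\beta<\beta_0$ with $L(\beta)=\varepsilon n$, and take $H=[n\Omega]$.

Let $x\in[nO_1]$ and $y\in[nO_2]$. Suppose that $x\leftrightarrow y$ in $H$ and that $\mathcal Q$ occurs. The projection of the path realizing $\mathcal Q$ intersects that of $\Gamma$ in both ends of the corridor. So this path visits $N$ both above and below the half-line defining $\Sigma$. Its portion between the two visits is odd, and $E_0$ occurs.

Let $\mathcal O$ be the circuit event. By Lemma 9, FKG and Proposition 8,
$$\phi_G^0(x\leftrightarrow y\text{ in }H,\ \mathcal O)\ge c\,\phi_G^0(x\leftrightarrow y\text{ in }H,\ \mathcal Q)\ge c'\,\phi^0_G(x\leftrightarrow y\text{ in }H).$$
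Summing over $x,y$ gives $\phi^0_G[X\mathbf 1_{\mathcal O}]\ge c'\phi^0_G[X]$. Cauchy–Schwarz and (7) give $\phi^0_G(\mathcal O)\ge c$. Since $\mathcal O$ is increasing, the bound also holds at $\beta_c$. ∎

## 5. Disconnection with free boundary conditions

Let $10R\le a<b$, put $b'=b+(r+2)R$, and let $G\supset\Lambda_{b'}$ be finite. Let $\Gamma$ now denote the first open circuit in $A(a,b)$, for a fixed order on circuits.

Let $Y\subset\Lambda_{a-R}$. Let $W\subset G\setminus\Lambda_{b'}$ be a vertex set, possibly random or empty, determined by the edges that are not in $\Lambda_{b'}$.

**Lemma 11.** There is a nondecreasing function $\psi$, depending only on $J$, with $\psi(\varepsilon)\to0$ as $\varepsilon\to0$, such that for all $\xi$,
$$\phi_G^\xi(\Gamma\text{ exists},\ W\not\leftrightarrow\Gamma)\le\psi\big(\phi_G^\xi(W\not\leftrightarrow Y)\big).$$

*Proof.* Consider a configuration in the event on the left. Let $H$ be the set of vertices joined to $W$ by open paths avoiding $N(\Gamma)$. Let $U$ be the set of all edges, open or closed, between $H$ and $N(\Gamma)$. The projection of any path from $W$ to $Y$ meets that of $\Gamma$. Hence any open path from $W$ to $Y$ uses an edge of $U$. Fix an integer $k\ge1$.

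If $|U|\le k$, close all edges of $U$. This disconnects $W$ from $Y$ and leaves $\Gamma,W,H,U$ unchanged. Each image has at most $2^k$ preimages. By finite energy, this case has probability at most $C^k\phi_G^\xi(W\not\leftrightarrow Y)$.

If $|U|>k$, construct one new configuration for each edge of $U$. Take a geodesic from its endpoint in $H$ to $\Gamma$. Let $\pi$ be the part of this geodesic starting at its last vertex connected to $W$. Close all edges at the interior vertices of $\pi$, then open $\pi$.

The path $\pi$ joins two distinct clusters, so no cycle is created and $\Gamma$ is unchanged. Its last edge is pivotal for $W\leftrightarrow\Gamma$. It is the only such edge incident to $\Gamma$, because a path stopped on reaching $\Gamma$ uses only one edge incident to $\Gamma$.

The new configuration therefore determines the location of the surgery. Each original configuration has at least $k/C$ distinct images, and each image has at most $C$ preimages. By finite energy, this case has probability at most $C/k$.

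Take $\psi(\varepsilon)=\inf_k(C^k\varepsilon+C/k)$. ∎

**Proposition 12.** For every $\lambda\ge3$ there is $c>0$ such that, at $\beta_c$ and for large $n$,
$$\phi^0_{\Lambda_{\lambda n}}(\Lambda_n\not\leftrightarrow\Lambda_{2n}^c)\ge c.$$

*Proof.* Let $\varepsilon>0$ be small, to be chosen in terms of $\lambda$ and $J$ only. Apply Proposition 10 in many disjoint annuli. This gives $\theta>0$ such that, with $m=\theta n$ and $n$ large,
$$\phi^0_{A(2m,n/3)}(\text{there is an open circuit})>1-\varepsilon.\tag{9}$$

Cover each of $\Lambda_n$ and $A(2n,\lambda n)$ by boxes $\Lambda_m(z)$ centred in its projection. We can do this with at most $K=K(\lambda,\theta)$ pairs consisting of one box from each cover.

Suppose that the probability in the statement is less than $\varepsilon^K$. By FKG, some pair of boxes is disconnected with probability less than $\varepsilon$. Translate and enlarge the domain. We obtain $v\in\mathbb Z^2$ with $n<\|v\|\le(\lambda+1)n$ and
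$$\phi^0_{\Lambda_{2\lambda n}}(\Lambda_m\leftrightarrow\Lambda_m(v))>1-\varepsilon.\tag{10}$$
By symmetry, (10) also holds for $v^\perp$. By continuity in finite volume, (9) and (10) hold at some $\beta\in(\beta_0/2,\beta_c)$. We work at this $\beta$.

For $z$ in the square lattice $\mathbb L=\mathbb Zv+\mathbb Zv^\perp$, let $\Gamma_z$ be the first open circuit in $z+A(2m,n/3)$. Put $\Gamma_z=\emptyset$ if there is none. For $z'=z+v$ or $z'=z+v^\perp$, call the bond $zz'$ *bad* unless $\Gamma_z\leftrightarrow\Gamma_{z'}$ in $\Lambda_{2\lambda n}(z)$.

Consider any boundary condition on $\Lambda_{2\lambda n}(z)$. Apply Lemma 11 around $z$, with $W=\Lambda_m(z')$ and $Y=\Lambda_m(z)$. It shows that $\Gamma_z\not\leftrightarrow\Lambda_m(z')$ has probability at most $\varepsilon+\psi(\varepsilon)$. Apply it again around $z'$, with $W=\Gamma_z$ and $Y=\Lambda_m(z')$. The bond is bad with probability at most
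$$\varepsilon'=\varepsilon+\psi(\varepsilon+\psi(\varepsilon)).$$

Any $k$ bonds of $\mathbb L$ include at least $k/C(\lambda)$ whose boxes are disjoint. By the domain Markov property, under the infinite-volume wired measure, the $k$ bonds are all bad with probability at most $(\varepsilon')^{k/C(\lambda)}$.

For small $\varepsilon$, Peierls' argument gives an infinite path of bonds that are not bad, with positive probability. The circuits along this path belong to one infinite open cluster. Hence $m(\beta,0)>0$, contradicting $\beta<\beta_c$. ∎

For fixed $0<a<b<9$ and large $n$, it follows that at $\beta_c$,
$$\phi^0_{\Lambda_{9n}}(\Lambda_{an}\not\leftrightarrow\Lambda_{bn}^c)\ge c.\tag{11}$$
To see this, use the covering argument with $m=(b-a)n/10$. Then apply Proposition 12 at scale $m$, with $\lambda$ so large that $\Lambda_{\lambda m}(z)\supset\Lambda_{9n}$ for all the centres $z$.

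## 6. Disconnection with wired boundary conditions

In this section $\beta=\beta_c$. Let $\mathcal B=\{\Lambda_n\not\leftrightarrow\Lambda_{2n}^c\}$. For large $n$, this event depends only on the edges of $\Lambda_{3n}$.

**Proposition 13.** For large $n$, $\phi^1_{\Lambda_{10n}}(\mathcal B)\ge c$.

We will exchange a wired configuration and a free configuration inside $\Lambda_{3n}$. This requires joining all the long paths of the wired configuration, and we have no useful bound on their number. Steps 2 and 3 show that it is typically enough to glue boundedly many of them.

*Proof.* Let $G'$ be $\Lambda_{10n}$ with its boundary vertices identified, and let $G=\Lambda_{9n}\subset G'$. Take independent $\eta_1\sim\mathbf P^\emptyset_{G'}$ and $\eta_2\sim\mathbf P_G^\emptyset$. Independently, take $\mathbf b$ on $G'$ and $\zeta$ on $G$ as in Lemma 3, and define $\tau$ and $\mathbf m$ as there. Then
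$$\omega_1=\eta_1\cup\mathbf b\sim\phi^1_{\Lambda_{10n}},\qquad\omega_2=\eta_2\cup(\mathbf b\cap G)\sim\phi^0_G.$$
By Lemma 3(b),
$$\text{given }(\tau,\mathbf m),\ \eta_2\text{ is a uniform even subgraph of }\mathbf m.\tag{12}$$

Put $q=(\min_et_e)^{2r}$, and fix an integer $j$ with $(1-q)^j\le1/10$.

**Step 1. An event for the free configuration.**

In each of $A(3n,4n)$ and $A(7n,8n)$, fix $j$ concentric subannuli. Take their widths, their mutual distances and their distances to the boundary of the containing annulus to be proportional to $n$. Call them the *inner* and *outer* rings. Let $\mathcal P$ be the event that:

* $\omega_2\in\mathcal B$;
* $\eta_2$ does not connect $\Lambda_{5n+R}$ to $\Lambda_{6n-R}^c$;
* $\eta_2$ contains a circuit in each of the $2j$ rings.

We claim that $\Pr(\mathcal P)\ge c$. Divide each ring into five annuli of equal width. Require that $\omega_2$ disconnects the inside from the outside of the first and of the fifth annulus in every ring. Require also $\mathcal B$ and $\Lambda_{5n+R}\not\leftrightarrow\Lambda^c_{6n-R}$ in $\omega_2$. By (11) and FKG, these requirements hold together with probability at least $c$.

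These events do not depend on the edges of the third annuli. By Proposition 10, with conditional probability at least $c$, each third annulus contains an $\omega_2$-open circuit. The cluster of each such circuit is confined to its ring.

Given $\omega_2$, the restrictions of $\eta_2$ to these $2j$ clusters are independent uniform even subgraphs. Each has an odd number of edges in $\Sigma$ with probability $1/2$, and in that case it contains a circuit. This proves the claim.

On $\mathcal P$, select one circuit of $\eta_2$ in each ring by a fixed rule.

**Step 2. Gluing a basis of arms.**

Let $G^\circ$ be $G$ with the edges of $\Lambda_{3n}$ removed. An *arm* is a self-avoiding path in $\eta_1\cap G^\circ$ from $\Lambda_{3n}$ to $\Lambda_{8n}^c$.

Let $M=A(5n,6n)$, and let $\Theta$ be the set of edges between $\Lambda_{11n/2}$ and its complement. For $F\subset\mathbf m$, define
$$f(F)=\big(|F\cap\Theta\cap K|\bmod2\big)_K,$$
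where $K$ ranges over the components of $\mathbf m\cap M$. The map $f$ is linear over $\mathbb F_2$. Every arm $P$ crosses $\Theta$ an odd number of times, so $f(P)\ne0$.

Let $d$ be the dimension of the span of the vectors $f(P)$ over all arms $P$. Choose arms $P_1,\dots,P_d$ whose vectors form a basis. These choices can be made measurable with respect to
$$\mathcal F=\sigma(\eta_1,\eta_2,\mathbf b,\zeta\cap M),$$
and $\mathcal P\in\mathcal F$.

Work on $\mathcal P$. The initial part of $P_i$, up to its first exit from $\Lambda_{4n}$, is near every inner circuit. Its final part, from its last visit to $\Lambda_{7n}$, is near every outer circuit. For each $i$ and each circuit, fix a *connector*: a path of length at most $r$ between the circuit and the corresponding part of $P_i$. Connectors lie in $G^\circ$ and avoid $M$. Connectors to different circuits are disjoint.

Let $\mathcal H\subset\mathcal P$ be the event that, in addition, $\zeta$ contains:

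* all $2j$ connectors of $P_1$;
* at least one inner connector and one outer connector of each $P_i$.

If $d=0$, there is no additional requirement.

Given $\mathcal F$, each connector lies in $\zeta$ with probability at least $q$. By the Harris inequality and the choice of $j$,
$$\Pr(\mathcal H\mid\mathcal F)\ge q^{2j}(9/10)^{2d}\,\mathbf 1_{\mathcal P}\ge q^{2j}(4/5)^d\,\mathbf 1_{\mathcal P}.\tag{13}$$

**Step 3. The rank bound.**

Let $k(\mathbf m)$ be the rank of $f$ on the space of even subgraphs of $\mathbf m$. By (12),
$$\mathrm E\big[2^{k(\mathbf m)}\mathbf 1_{f(\eta_2)=0}\big]=1.\tag{14}$$

On $\mathcal P$ we have $f(\eta_2)=0$. Indeed, consider a component of $\eta_2\cap M$. Each of its odd-degree vertices lies in $\Lambda_{5n+R}$ or outside $\Lambda_{6n-R}$. By the definition of $\mathcal P$, they all lie on the same side. The number of them in $\Lambda_{11n/2}$ is therefore even. This number has the same parity as the number of edges of the component in $\Theta$.

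On $\mathcal H$ we have $k(\mathbf m)\ge d-1$. Indeed, for $i\ge2$, the starting points of $P_i$ and $P_1$ are joined in $\mathbf m\setminus\Theta$ through their initial parts, two connectors and an inner circuit. Their final points are joined in the same way through an outer circuit. Reducing the resulting closed walk modulo $2$ gives an even subgraph of $\mathbf m$ with image $f(P_i)+f(P_1)$. These $d-1$ vectors are independent.

Thus (14) gives $\mathrm E[2^d\mathbf 1_{\mathcal H}]\le2$. By (13),
$$\mathrm E\big[(8/5)^d\mathbf 1_{\mathcal P}\big]\le2q^{-2j}.$$
Since $5/4\le8/5$, Cauchy–Schwarz and (13) now give
$$\Pr(\mathcal P)^2\le\mathrm E\big[(4/5)^d\mathbf 1_{\mathcal P}\big]\;\mathrm E\big[(5/4)^d\mathbf 1_{\mathcal P}\big]\le2q^{-4j}\Pr(\mathcal H).$$
Hence $\Pr(\mathcal H)\ge c$.

**Step 4. Exchanging the configurations.**

Let $\mathcal S$ be the event that some even subgraph of $\mathbf m$ agrees with $\tau$ on the edges of $\Lambda_{3n}$. This event is determined by $(\tau,\mathbf m)$. We show that $\mathcal H\subset\mathcal S$.

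On $\mathcal H$, the arms $P_1,\dots,P_d$ lie in one component of $\mathbf m\cap G^\circ$. For any other arm $P$, the vector $f(P)$ is a nonzero combination of the $f(P_i)$. So $P$ meets a component of $\mathbf m\cap M$ that is also met by some $P_i$. Therefore *all* arms lie in one component of $\mathbf m\cap G^\circ$.

Let $U=\partial(\eta_1\cap\Lambda_{3n})$. The odd-degree vertices of $\eta_1\cap G^\circ$ are the vertices of $U$ and some vertices outside $\Lambda_{8n}$. So a component of $\eta_1\cap G^\circ$ that contains no arm contains an even number of vertices of $U$.

The same then holds for each component of $\mathbf m\cap G^\circ$ that contains no arm. At most one component remains, and it holds for that one too because $|U|$ is even.

Pair the vertices of $U$ by paths within components, and add these paths modulo $2$. This gives $F\subset\mathbf m\cap G^\circ$ with $\partial F=U$. Then
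$$\big((\eta_1\cap\Lambda_{3n})\cup F\big)\triangle\eta_2$$
is an even subgraph of $\mathbf m$ that agrees with $\tau$ on $\Lambda_{3n}$. So $\mathcal H\subset\mathcal S$.

On $\mathcal S$, choose such an even subgraph as a function of $(\tau,\mathbf m)$. Take its symmetric difference with both $\eta_1$ and $\eta_2$. By (12), this preserves their conditional law. It exchanges their restrictions to $\Lambda_{3n}$. Since $\mathbf b$ is independent of $(\eta_1,\eta_2,\zeta)$,
$$\phi^1_{\Lambda_{10n}}(\mathcal B)\ge\Pr(\omega_1\in\mathcal B,\ \mathcal S)=\Pr(\omega_2\in\mathcal B,\ \mathcal S)\ge\Pr(\mathcal H)\ge c.$$
This proves the proposition. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* Item 1 follows from Proposition 10 and comparison of boundary conditions.

The lower bound in item 3 follows in the same way from Proposition 8. Take $\Omega=(-\varepsilon,\kappa+\varepsilon)\times(0,1)$, with $O_1=\Omega\cap\{w_1<0\}$ and $O_2=\Omega\cap\{w_1>\kappa\}$.

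For item 2, cover the $R$-neighbourhood of the middle curve of the annulus by boundedly many boxes $\Lambda_m(z)$. Take $m$ to be a small enough multiple of $n$ that every $\Lambda_{10m}(z)$ lies in the domain and no crossing fits inside one $\Lambda_{2m}(z)$. By Proposition 13, each event $\Lambda_m(z)\not\leftrightarrow\Lambda_{2m}(z)^c$ has probability at least $c$, whatever $\xi$ is. The covering argument gives item 2.

The same argument along the segment $\{\kappa n/2\}\times[0,n]$ gives the upper bound in item 3. ∎

*Proof of Corollary 2.* Apply item 2 of Theorem 1 successively in disjoint dyadic annuli. For $\bar x=0$ this gives
$$\langle\sigma_x\rangle^+_{\Lambda_n,\beta_c}\le\phi^1_{\Lambda_n}(x\leftrightarrow\partial\Lambda_n)\le Cn^{-\alpha},$$
where $\partial\Lambda_n$ is the set of vertices of $\Lambda_n$ with a neighbour outside it. Hence $m(\beta_c,0)=0$. The plus and minus states are stochastically ordered and have the same one-site marginals, so they coincide. The Gibbs state is therefore unique.

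If $x\leftrightarrow y$, then $x$ and $y$ are connected to the boundaries of disjoint boxes of radius $\|\bar y\|/3$ around them. The domain Markov property gives the bound on the two-point function.

Finally, the derivatives of $\langle\sigma_x\rangle^+_{\Lambda_n,\beta,h}$ in $\beta$ and in $h$ are sums of at most $Cn^2$ bounded covariances. Hence, for every $n\ge1$,
$$m(\beta,h)\le Cn^{-\alpha}+Cn^2(\beta-\beta_c+h).$$
Optimizing over $n$ gives the last bound. ∎
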